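\documentclass[12pt,a4paper,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{subsection}
\swapnumbers
\theoremstyle{definition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{definition}[equation]{Definition}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{remark}[equation]{Remark}
\newtheorem*{theorem1}{Theorem 1}
\newtheorem*{theorem2}{Theorem 2}
\newtheorem*{theorem3}{Theorem 3}
\newtheorem*{theorem4}{Theorem 4}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathfrak M}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Cp}{\operatorname{Cap}}
\newcommand{\sif}{$\sigma$\nobreakdash-field}

\begin{document}

\title{Noise as a Boolean algebra of domains.\\ The greatest extension}
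\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every noise over $\R^n$ has a greatest extension to a Boolean algebra of
measurable sets. This extension covers the whole noise-type completion if the
noise is not black. For black noises it can fail to do so, in every dimension.
For the black noise of percolation it does cover the completion, and its domains
are exactly the sets that are quasi-clopen for the Riesz capacity of order $5/4$.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

A noise attaches \sif s to simple domains of $\R^n$. Tsirelson \cite{Ts1} asked
for the greatest class of domains that a given noise admits, and distinguished two
problems: (a) to enlarge the family of \sif s; (b) to attach domains to the new
\sif s. He solved (a) by the noise-type completion \cite[Theorems 1, 2]{Ts1},
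\cite[Theorem 1.7]{Ts3}. Regarding (b), there is a spectral criterion for regular
open sets \cite[Prop.~3b9]{Ts2}, and Vidmar and Warren \cite{VW} gave a full
solution for one nonclassical noise, the noise of splitting. They left the general
case open, black noises in particular. For percolation, Schramm and Smirnov
\cite[Sect.~1]{SS} allow boundaries of finite length and point to $5/4$ as the
critical dimension of a boundary. The subject of this paper is problem (b) for an
arbitrary noise.

Let $\La$ be the lattice of complete sub-\sif s of a probability space whose
$H=L_2$ is separable and has dimension greater than one. Its least and greatest
elements are $0$ and $1$. It is topologized by strong convergence of the
conditional expectations $Q_x$, $x\in\La$. A \emph{noise-type Boolean algebra} is
a sublattice $B\ni0,1$ of $\La$ that is a Boolean algebra in which every $x$ is
independent of its complement $x'$. Its \emph{completion} $C$ is the greatest
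noise-type Boolean algebra between $B$ and its closure $\Cl(B)$.

Let $\M$ be the Boolean algebra of measurable subsets of $\R^n$ modulo Lebesgue
null sets, with local convergence in measure. The boxes generate the subalgebra
$A$ of \emph{elementary} sets. A \emph{noise} over $\R^n$ is a homomorphism
$a\mapsto x_a$ of $A$ onto a noise-type Boolean algebra $B$, such that the $x_a$
with bounded $a$ generate $1$, together with a strongly continuous measure
preserving action of $\R^n$ in which $t$ sends $x_a$ to $x_{a+t}$. The noise is
\emph{black} if only $f=0$ satisfies $f=Q_xf+Q_{x'}f$ for all $x\in B$.

In the definition of $C$ the new \sif s are limits of the old ones. We require the
same of domains and \sif s jointly. An \emph{extension} of the noise is a
homomorphism $\varphi$ from a Boolean algebra $A_1$, $A\subset A_1\subset\M$, onto
a noise-type Boolean algebra, such that $\varphi(a)=x_a$ on $A$ and for each
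$E\in A_1$ there are $a_k\in A$ with $a_k\to E$ and $x_{a_k}\to\varphi(E)$.

\begin{theorem1}
Every noise over $\R^n$ has an extension $\Phi:\hat A\to\La$ of which all other
extensions are restrictions. It is one-to-one, commutes with shifts, and takes
values in $C$.
\end{theorem1}

\begin{theorem2}
If the noise is not black then $\Phi$ is an isomorphism of $\hat A$ onto $C$.
\end{theorem2}

It is natural to expect Theorem 2 to hold for all noises. It does not, and no
other way of assigning domains can repair this.

\begin{theorem3}
For every $n\ge1$ there is a black noise over $\R^n$ whose completion contains a
shift-invariant \sif\ other than $0$ and $1$. Hence no isomorphism between $C$ and
a subalgebra of $\M$ commutes with shifts.
\end{theorem3}

Black noises are known over $\R$ \cite{TV} and $\R^2$ \cite{SS,EF,GGH}; we know of
no earlier example for $n\ge3$.

For percolation, the example that motivated \cite{Ts1}, the answer is positive and
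explicit. Put $s=5/4$ and, for $U\subset\R^2$,
\[
I(\nu)=\iint|t-u|^{-s}\,\nu(dt)\,\nu(du),\qquad \Cp(U)=\sup_\nu 1/I(\nu),
\]
where $\nu$ runs over probability measures with compact support in $U$. Denote
Lebesgue measure by $|\cdot|$. Call $E\in\M$ \emph{quasi-clopen} if for every open
square $S$ and $\eps>0$ there are disjoint compact sets $F,F'$ with
\[
|F\setminus E|=|F'\cap E|=0,\qquad \Cp\bigl(S\setminus(F\cup F')\bigr)<\eps .
\]

\begin{theorem4}
For the scaling limit of critical site percolation on the triangular lattice:

(a) $\Phi(\hat A)=C$, and $C$ contains every noise-type Boolean algebra that
contains $B$;

(b) $\hat A$ consists exactly of the quasi-clopen sets.
\end{theorem4}

Thus for percolation the density hypothesis can be deleted from the definition of
the completion. In particular, this noise is not a product of two noises.

\section{The greatest extension}

\subsection{Preliminaries: \sif s}

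We use the following facts from \cite{Ts1}. Monotone sequences in $\La$ converge.
If $Q_x,Q_y$ commute then $Q_xQ_y=Q_{x\wedge y}$, and in this case $x,y$ are
independent if and only if $x\wedge y=0$. Write $H_x=Q_xH$. For independent $x,y$
and $u\le x$, $v\le y$,
\begin{equation}\label{tensor}
H_{x\vee y}=H_x\otimes H_y,\qquad Q_{u\vee v}=Q_u\otimes Q_v ,
\end{equation}
and $(u,v)\mapsto u\vee v$ is a continuous lattice embedding. In particular,
\begin{equation}\label{squeeze}
u\vee v=1\quad\text{implies}\quad u=x,\ v=y .
\end{equation}
The projections $Q_x$, $x\in\Cl(B)$, commute. The completion $C$ consists of the
elements of $\Cl(B)$ having a complement in $\Cl(B)$, and
$z=(z\wedge x)\vee(z\wedge x')$ for $z\in\Cl(B)$, $x\in C$.

\subsection{Preliminaries: spectral sets}

We represent elementary sets by regular open sets and abbreviate $Q_{x_a}$ to
$Q_a$, $H_{x_a}$ to $H_a$. Hyperplanes are always orthogonal to a coordinate axis.
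Let $L_\de$ be the $\de$-neighborhood of a hyperplane $L$. Its complement $L'_\de$
consists of two shifted half-spaces, so $x_{L'_\de}\uparrow1$ as $\de\downarrow0$,
by \eqref{tensor} and continuity of shifts. It follows that every $a\in A$ is
exhausted by elementary $a_k$ with compact closures in $a$ such that
$x_{a_k}\uparrow x_a$ and $x_{a'_k}\downarrow x_{a'}$.

Under this condition, \cite[Sect.~3b]{Ts2} gives a projection-valued measure $\Pi$
on the space of compact sets $K\subset\R^n$ (the \emph{spectral sets}, the empty
set included) such that $Q_a=\Pi\{K\subset\bar a\}$. We put
$\mu_f(\cdot)=\|\Pi(\cdot)f\|^2$. Since $x_{L'_\de}\uparrow1$, almost every $K$
avoids a given hyperplane. Thus
\[
Q_a=\Pi\{K\subset a\},\qquad P_a:=1-Q_{a'}=\Pi\{K\text{ meets }a\}.
\]
These relations determine $\Pi$, so $\Pi$ is covariant under shifts.

Let $p(K)$ be the lexicographically first point of $K\ne\emptyset$. A nonzero
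shift-invariant measure class on $\R^n$ is the Lebesgue class. Therefore, for
Borel $N$,
\begin{equation}\label{leb}
\Pi\{K\ne\emptyset,\ p(K)\in N\}=0\quad\text{if and only if}\quad|N|=0 .
\end{equation}

For compact $F$ let $x_F=\inf\{x_a:a\supset F\}$. This is a decreasing limit of
elements of $B$, and $Q_{x_F}=\Pi\{K\subset F\}$. Hence
$x_{F\cap F'}=x_F\wedge x_{F'}$, and $x_F=0$ if $|F|=0$.

\subsection{Admissible sets}

Spectral sets are also used in \cite{VW} to attach \sif s to measurable sets. We
need a variant that ignores null sets.

\begin{definition}
For $E\in\M$ put
\[
\Phi(E)=\sup\{x_F:F\text{ compact},\ |F\setminus E|=0\}.
\]
The set $E$ is \emph{admissible} if $\Phi(E)\vee\Phi(E^c)=1$. The class of
admissible sets is denoted by $\hat A$.
\end{definition}

The family under the supremum is directed and $H$ is separable, so $\Phi(E)$ is the
limit of $x_{F_k}$ for an increasing sequence $F_k$. It follows that
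\[
\Phi(E)\in\Cl(B),\qquad\Phi(E_1\cap E_2)=\Phi(E_1)\wedge\Phi(E_2),\qquad
\Phi(\emptyset)=0 .
\]
So $\Phi(E)$ and $\Phi(E^c)$ are independent, and by \eqref{squeeze},
\begin{equation}\label{crit}
\text{if }x\le\Phi(E),\ y\le\Phi(E^c),\ x\vee y=1,\text{ then }E\in\hat A
\text{ and }x=\Phi(E).
\end{equation}
In particular, $A\subset\hat A$ and $\Phi(a)=x_a$. Also,
\begin{equation}\label{inner}
\Pi\{K\subset E\}\le Q_{\Phi(E)}\quad\text{for every $G_\de$ set }E .
\end{equation}
Indeed, $\mu_f$ is inner regular, and the union of a compact family of compact
subsets of $E$ is a compact subset of $E$.

\begin{lemma}\label{limit}
If $x_{a_k}\to x$ then $x=\sup_mx_{F_m}$ for some increasing compact sets $F_m$. If
in addition $a_k\to E$ then $x\le\Phi(E)$.
\end{lemma}

\begin{proof}
Along a subsequence the indicators of the events $\{K\subset\bar a_k\}$ converge
almost everywhere. Thus $Q_x=\Pi(\bigcup_m\{K\subset F_m\})$, where
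$F_m=[-m,m]^n\cap\bigcap_{k\ge m}\bar a_k$. If $a_k\to E$ then
$|F_m\setminus E|=0$.
\end{proof}

\begin{proof}[Proof of Theorem 1]
If $E\in\hat A$ then $\Phi(E)\in C$ and $\Phi(E)'=\Phi(E^c)$. For
$E_1,E_2\in\hat A$, the complement of $\Phi(E_1\cap E_2)$ in $C$ is
$\Phi(E_1^c)\vee\Phi(E_2^c)\le\Phi((E_1\cap E_2)^c)$. Hence
$E_1\cap E_2\in\hat A$. So $\hat A$ is a Boolean algebra and $\Phi:\hat A\to C$ is a
homomorphism, which clearly commutes with shifts.

If $E\in\hat A$ and $\Phi(E)=0$ then $\Phi(E^c)=1$. So there are compact $F_k$ with
$|F_k\cap E|=0$ such that almost every $K$ lies in some $F_k$. By \eqref{leb},
$\bigcup F_k$ has full measure, whence $|E|=0$. Thus $\Phi$ is one-to-one.

Given $E$, take increasing compact $F_k$ with $|F_k\setminus E|=0$, $F_k\to E$ and
$x_{F_k}\to\Phi(E)$. Sufficiently small elementary neighborhoods $a_k$ of $F_k$
satisfy $a_k\to E$ and $x_{a_k}\to\Phi(E)$. So $\Phi$ is an extension.

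If $\varphi$ is any extension then $\varphi(E)\le\Phi(E)$ and
$\varphi(E^c)\le\Phi(E^c)$ by Lemma \ref{limit}. By \eqref{crit}, $E\in\hat A$ and
$\varphi(E)=\Phi(E)$.
\end{proof}

\subsection{Noises that are not black}

As in \cite{VW}, the domain is read off from the classical part of the noise.

\begin{proof}[Proof of Theorem 2]
The equalities $f=Q_af+Q_{a'}f$, $a\in A$, say that $\mu_f$ is carried by one-point
sets. So the restriction of $\Pi$ to one-point sets is nonzero. By shift covariance
it belongs to the Lebesgue class. Therefore $x_F\ne0$ whenever $|F|>0$.

Let $x\in C$. By Lemma \ref{limit}, $x=\sup x_{F_m}$ and $x'=\sup x_{F'_m}$ with
increasing $F_m,F'_m$. Since $x_{F_m\cap F'_m}\le x\wedge x'=0$, we have
$|F_m\cap F'_m|=0$. For $E=\bigcup F_m$ we get $x\le\Phi(E)$ and
$x'\le\Phi(E^c)$, and \eqref{crit} applies.
\end{proof}

\section{A completion that is not indexed by domains}

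We build two noises which take turns in being the more sensitive one. Each is an
inverse limit of white noises. Inverse limits were first used to produce a black
noise by Tsirelson and Vershik \cite{TV}.

\subsection{A sensitive transformation of white noise}

Let $W$ be a Gaussian white noise on $\R^n$ and $\G(U)$ the \sif\ of its
restriction to $U$. For $0<\rho<1$ let $W^\rho$ be a white noise jointly Gaussian
with $W$, with correlation $\rho$. For a square integrable functional $g$ with
Wiener chaos components $g_k$ put
\[
c_\rho(g)=\E\,g(W)g(W^\rho)=\sum_k\rho^k\|g_k\|^2 .
\]
Conditioning on $\G(U)$ multiplies the kernel of $g_k$ by $1_{U^k}$. This gives
three facts.

(i) $c_\rho(g)\to\|g\|^2$ as $\rho\to1$, and $c_\rho(g)\to(\E g)^2$ as $\rho\to0$.

(ii) If $a_j\in A$ and $1_{a_j}\to\rho$ weakly$^*$ in $L_\infty$ (such $a_j$ exist),
then $\|\E(g\,|\,\G(a_j))\|^2\to c_\rho(g)$.

(iii) $\|g-\E(g\,|\,\G(L'_\de))\|\to0$ as $\de\to0$, uniformly over hyperplanes $L$.

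For each $m$ fix disjoint cubes $b_1,\dots,b_m\subset(-1,0)^n$, and define
$R=R_{\de,m}$ by
\[
(RW)(\psi)=\int\psi(t)\,\xi(t)\,W(dt),\qquad
\xi(t)=\prod_{j=1}^m\operatorname{sgn}W(t+\de b_j).
\]
This is an It\^o integral, with the first coordinate as time; $\xi$ is predictable.
The map $R$ commutes with shifts. The restriction of $RW$ to $U$ is determined by
that of $W$ to the $\de$-neighborhood of $U$. (Distances in this section are taken
in the maximum norm.)

\begin{lemma}\label{sens}
$RW$ is a white noise. For every $g$,
\[
\lim_{\de\to0}c_\rho(g\circ R_{\de,m})=c_{\rho\kappa^m}(g),\qquad
\text{where }\kappa=\tfrac2\pi\arcsin\rho<1 .
\]
\end{lemma}

\begin{proof}
Let $\psi_1,\psi_2$ be bounded with compact support. Then
$Y=(RW)(\psi_1)+(RW^\rho)(\psi_2)$ is the terminal value of a continuous martingale
with bounded total quadratic variation
\[
V=\int(\psi_1^2+\psi_2^2+2\rho\,\psi_1\psi_2\,\xi\xi^\rho)\,dt ,
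\]
where $\xi^\rho$ is built from $W^\rho$. So $\E\exp(iY+V/2)=1$. The case $\psi_2=0$
shows that $RW$ is a white noise. The field $\xi\xi^\rho$ is bounded, has mean
$\kappa^m$, and its values at distance more than $\de$ are independent. Hence, as
$\de\to0$, $V$ converges in probability to the constant obtained by replacing
$\xi\xi^\rho$ with $\kappa^m$. This proves the claim for linear combinations of the
functionals $e^{iW(\psi)}$. They are dense, and $g\mapsto g\circ R$ is an isometry.
\end{proof}

\subsection{The construction}

\begin{proof}[Proof of Theorem 3]
Call the index $i\in\{1,2\}$ \emph{active} at step $k$ if $i\equiv k\pmod2$, and
\emph{passive} otherwise. Given parameters $\de_k,m_k$, Kolmogorov's theorem gives
two independent sequences of white noises $(W^i_k)_{k\ge1}$ with
\[
W^i_k=R_{\de_k,m_k}W^i_{k+1}\ \text{ for active }i,\qquad
W^i_k=W^i_{k+1}\ \text{ for passive }i .
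\]
Shifts act on them strongly continuously. Let $y_i$ be the \sif\ generated by the
$i$th sequence, and let $\G^i_k(U)$ refer to $W^i_k$. Fix a dense sequence of
functionals $g_j$ and put $\mathcal D^i_k=\{g_j(W^i_l):j,l\le k\}$. Its elements are
functionals of $W^i_k$ that involve only parameters with indices less than $k$.

We choose the parameters inductively, together with elementary sets $a_k$. Let
$n_k\ge1$ bound the number of hyperplanes forming the boundary of $a_k$, and let
$n_0=\de_0=1$. At step $k$, the quantity $c_\rho(f)$ is computed with $f$ regarded
as a functional of $W^i_{k+1}$.

First, by (i), take $\rho$ such that $c_\rho(f)>\|f\|^2-1/k$ for
$f\in\mathcal D^i_k$, $i$ passive.

Second, by (i), (iii) and Lemma \ref{sens}, take $m_k$ large and then
$\de_k\le\de_{k-1}/2$ so small that $c_\rho(f)<(\E f)^2+1/k$ for
$f\in\mathcal D^i_k$, $i$ active, and that for both $i$, all $f\in\mathcal D^i_k$
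and all $L$,
\begin{equation}\label{slab}
\|f-\E(f\,|\,\G^i_k(L'_{2\de_k}))\|\le1/(kn_{k-1}).
\end{equation}

Third, by (ii), take $a_k$ such that $\|\E(f\,|\,\G^i_{k+1}(a_k))\|^2$ satisfies the
same strict inequalities as $c_\rho(f)$.

Let $\Delta_k=\sum_{j\ge k}\de_j\le2\de_k$, and let $a^{(k)}$ be the set of points
at distance more than $\Delta_k$ from the complement of $a$. The \sif s
$\G^i_k(a^{(k)})$ increase in $k$; denote their supremum by $x^i_a$. Disjoint sets
get independent \sif s, and the $x^i_a$ with bounded $a$ generate $y_i$.

Consider an elementary partition of $\R^n$ whose boundaries lie in $l$ hyperplanes,
and remove their $2\de_k$-neighborhoods. By \eqref{slab}, conditioning
$f\in\mathcal D^i_k$ on the restriction of $W^i_k$ to the remaining set gives
$\tilde f$ with $\|f-\tilde f\|\le l/(kn_{k-1})$. This $\tilde f$ is measurable with
respect to the join of the $x^i_a$ over the parts $a$. Letting $k\to\infty$ we see
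that this join is $y_i$. By \eqref{tensor} and \eqref{squeeze}, $a\mapsto x^i_a$ is
a noise on $y_i$. Moreover, independence gives
$Q_{x^i_a}\tilde f=\E(\tilde f\,|\,\G^i_k(a))$ for each part $a$. We apply this to
the partition $\{a_k,a'_k\}$ at step $k+1$ and get
\[
\|Q_{x^i_{a_k}}f-\E(f\,|\,\G^i_{k+1}(a_k))\|\le2/(k+1)\quad
\text{for }f\in\mathcal D^i_k .
\]
Thus $x^i_{a_k}\to y_i$ along the steps where $i$ is passive, and $x^i_{a_k}\to0$
along the steps where it is active.

For the product noise $x_a=x^1_a\vee x^2_a$ we obtain $x_{a_k}\to y_1$ along even
$k$ and $x_{a_k}\to y_2$ along odd $k$. So $y_1,y_2$ are complementary elements of
$\Cl(B)$ and belong to $C$. They are nontrivial and shift-invariant, whereas the
only shift-invariant elements of $\M$ are $\emptyset$ and $\R^n$. By Theorems 1
and 2, the noise is black.
\end{proof}

\section{The noise of percolation}

\subsection{Preliminaries: crossings and arms}

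A \emph{quad} $q$ is an embedding of $[0,1]^2$ into the plane, and $f_q$ is the
indicator of its open left-right crossing. A quad is \emph{rectilinear} if its
boundary consists of finitely many horizontal and vertical segments. Such quads are
dense in the uniform metric. We use the following known results.

\smallskip
(P1) \cite{SS}, \cite[Sect.~2]{GPS2}. The scaling limit exists and is invariant
under shifts and dilations. The $f_q$ generate its \sif; they are nonconstant, and
$q\mapsto f_q\in H$ is continuous. The \sif s $x_a$ generated by the quads inside
$a$ form a noise. Discrete crossing indicators converge jointly in law to the $f_q$.
By the noise property, this remains true jointly for finitely many configurations
obtained by resampling elementary sets.

\smallskip
(P2) \cite{SW}, \cite[Sect.~2]{GPS2}. The event of four alternating arms across a
square annulus with sides $r<R$ converges, jointly with the configuration, to an
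event in the \sif\ of the annulus. Its probability is comparable to $(r/R)^s$. (The
exponent is from \cite{SW}; quasi-multiplicativity and dilation invariance give the
bounds up to constants.)

\smallskip
We also use Kesten's separation of arms \cite{Ke}, \cite[Sect.~4]{No}, in the
discrete model. An arm is \emph{fenced} if it is attached at its end to a short
transversal path of the same color just beyond the boundary. For a square $S$ of
side $\ell$, let $2S$, $4S,\dots$ be the concentric squares of sides
$2\ell,4\ell,\dots$

\smallskip
(P3) For every $\theta>0$ there is $\de>0$ with the following property. Outside an
event of probability at most $\theta$, which depends only on the sites outside $2S$,
any alternating arms across $4S\setminus2S$ can be replaced by arms with the same
colors and starting points whose outer ends are fenced and at least $\de\ell$ apart.

\smallskip
(P4) The four-arm probability changes by a bounded factor if the arms must have
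fenced ends at prescribed, separated places. Fenced arms can be prolonged along
prescribed disjoint corridors of bounded shape at the cost of a constant factor.
The latter follows from the Russo--Seymour--Welsh (RSW) bounds and the generalized
FKG inequality, and is valid under any condition on the sites away from the fences
and corridors.

\smallskip
Discrete estimates are meant for all sufficiently small meshes, with constants not
depending on the mesh. From now on $f=f_{q_0}$ for a rectilinear quad $q_0$, and $Z$
is a compact subset of its interior. Constants in $\lesssim$, $\gtrsim$ may depend
on $q_0$ and $Z$. Let $D(t,r)$ be the square of side $r$ centered at $t$, and let
$\om^V$ be the configuration $\om$ resampled on $V$.

Resampling a square can change a crossing only if four arms traverse every
surrounding annulus that does not meet the boundary of the quad. As in \cite{GPS1},
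this gives, for $t,u\in Z$ and small $r,r'$,
\begin{align}
\mu_f\{K\text{ meets }D(t,r)\}&\lesssim r^s,\label{one}\\
\mu_f\{K\text{ meets }D(t,r)\text{ and }D(u,r')\}&\lesssim(rr')^s|t-u|^{-s}.
\label{two}
\end{align}
Indeed, $\|P_Vf\|^2=\frac12\E(f(\om)-f(\om^V))^2$, and for disjoint $V_1,V_2$,
\begin{equation}\label{mixed}
\|P_{V_1}P_{V_2}f\|^2=\tfrac14\,
\E\bigl(f(\om)-f(\om^{V_1})-f(\om^{V_2})+f(\om^{V_1\cup V_2})\bigr)^2 .
\end{equation}
If $r,r'\le|t-u|/10$, the last expression is nonzero only when there are four arms
in each of three disjoint annuli: one around each square, up to scale $|t-u|$, and
one around both. Otherwise \eqref{two} follows from \eqref{one}. The bound
\eqref{one} also holds for polynomials in crossing indicators, away from the
boundaries of their quads.

\subsection{Gluing}

A \emph{cross} $X$ consists of a rectilinear quad (the \emph{center}) and four
disjoint rectilinear quads (the \emph{tabs}) attached from outside along subarcs of
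its four sides. Let $X^+$ be the center with the left and right tabs, and $X^-$ the
center with the other two. Their crossings join the far ends of the tabs.

\begin{lemma}\label{link}
In the discrete model, let $t,u\in Z$ and let $r,r',|t-u|$ be small.

(a) For a fixed cross $X$ and its copy $t+rX$ there is an event $G$ with
$\PP(G)\gtrsim r^s$, on which an open crossing of $t+rX^+$ implies $f=1$ and a
closed crossing of $t+rX^-$ implies $f=0$.

(b) For a fixed cross $X\subset D(0,11)$ and copies $t+rX$, $u+r'X$ with
$r,r'\le|t-u|/50$, there is an event $G$ with $\PP(G)\gtrsim(rr')^s|t-u|^{-s}$, on
which open crossings of both copies of $X^+$ imply $f=1$ and a closed crossing of
either copy of $X^-$ implies $f=0$.

In both cases $G$ does not depend on the centers, is increasing in the left and
right tabs, and is decreasing in the other tabs.
\end{lemma}

\begin{proof}
(a) Require an open path across each of the left and right tabs, separating its far
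end from the center, and an open connection from it to the corresponding side of
$q_0$. Require the same with closed paths for the other two tabs. Open paths must
avoid $t+rX^-$ and closed paths must avoid $t+rX^+$. (Reflecting the parametrization
of $q_0$ if needed, we may assume that the cyclic orders agree.) This event has the
stated properties. It is obtained by prolonging four fenced arms at both ends, so
(P2) and (P4) give the bound.

(b) Connect the two crosses in series by such open paths, and in parallel by such
closed paths. This event is obtained from fenced arms in the three annuli used for
\eqref{two}, by prolongations as in (P4).
\end{proof}

\begin{lemma}\label{copy}
Let $q$ be a rectilinear quad and $\eps>0$. For $t\in Z$ and small $r$, let $V$ be
the interior of $t+rq$. In the scaling limit,
\[
\PP\{\PP(f\ne f_{t+rq}\,|\,x_{V'})\le\eps\}\gtrsim r^s ,
\]
with a constant depending on $q$ and $\eps$.
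\end{lemma}

\begin{proof}
Take a cross with center $q$ and thin tabs covering almost all of its sides. By
continuity in (P1), we can arrange that the probabilities of an open crossing of
$X^+$ and of a closed crossing of $X^-$ add up to more than $1-\eps/2$. Work in the
discrete model with $G$ from Lemma \ref{link}(a). Harris' inequality, applied given
the sites outside $t+rX^\pm$, shows that conditioning on $G$ decreases neither
probability. Hence $\PP(f\ne f_{t+rq}\,|\,G)\le\eps/2$. Since $G$ depends only on
the sites outside $V$, the conditional probability in the statement is at most
$\eps$ with probability at least $\PP(G)/2$. The moments of this conditional
probability converge as the mesh tends to zero, by (P1). So it converges in law, and
the bound passes to the limit.
\end{proof}

In the rest of this subsection the model is discrete and $V$ is an elementary subset
of a square $S$. For $j=2,4$, let $J_j(V,S)$ be the event that $jS$ contains an
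$\om$-open path and an $\om^V$-closed path whose four endpoints lie on the boundary
of $jS$ and alternate. Take the cross $X$ with center $8S$ whose tabs are squares of
the size of $S$, placed at the midpoints of the sides. Let $J^*(V,S)$ be the event
that $X^+$ has an open crossing in $\om$ and $X^-$ has a closed crossing in $\om^V$.

If two paths of these colors have alternating endpoints on the boundary of a larger
Jordan domain, then $J_j(V,S)$ occurs. Indeed, they meet only in $V$ and have odd
intersection number, so some pair of their arcs in $jS$ has odd intersection number.
We call this \emph{restriction}.

\begin{lemma}\label{step}
For every $\theta>0$ there is $M_\theta$ such that, whenever $S$ is divided into
$b^2$ equal squares $S_i$ with $b\ge4$,
\[
\PP(J_4(V,S))\le M_\theta\,\PP(J^*(V,S))+\theta\sum_i\PP(J_4(V\cap S_i,S_i)).
\]
\end{lemma}

\begin{proof}
By restriction $J_4(V,S)\subset J_2(V,S)$, and $J_2(V,S)$ is independent of the
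exceptional event of (P3). So the exceptional part of $J_4(V,S)$ has probability at
most $\theta\,\PP(J_2(V,S))$.

On the rest of $J_4(V,S)$, apply (P3) to the four terminal arms of the two paths;
note that $\om=\om^V$ outside $S$. The new arms are still attached to the old paths,
and still alternate. Up to a small multiple of $\de\ell$ there are boundedly many
positions for their ends. For each position, (P4) prolongs them through the four
tabs. So this part has probability at most $M_\theta\,\PP(J^*(V,S))$.

On $J_2(V,S)$, split the boundary of $2S$ into four arcs, one around each endpoint.
The resulting quad is crossed in $\om$ and not in $\om^V$. Pass from $\om$ to $\om^V$
by resampling the sets $V\cap S_i$ one at a time. At some step $i$ the open crossing
is replaced by a closed crossing in the other direction. The two configurations of
that step are distributed as $(\om,\om^{V\cap S_i})$, and $4S_i\subset2S$.
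Restriction gives $\PP(J_2(V,S))\le\sum_i\PP(J_4(V\cap S_i,S_i))$.
\end{proof}

\subsection{Sets of small capacity are rarely hit}

\begin{proposition}\label{hit}
For open $U\subset\R^2$, $\ \mu_f\{K\text{ meets }U\cap Z\}\lesssim\Cp(U)$.
\end{proposition}

We first prove a lemma. Put $n_0=201^2$ and fix a power $b$ of $2$ with
$b^s\ge2n_0$. Enlarging $Z$ slightly and covering it by finitely many small dyadic
squares, we may work in one such square $S_0$. Divide it repeatedly into $b^2$
children, and let $\ell_k$ be the side at level $k$. Two children of a square are
\emph{distant} if their centers are at least $100$ of their sides apart. Let $V$ be
a union of squares of level $N$, and put
$\ga(S)=\mu_f\{K\text{ meets }V\cap S\}$. No constant below depends on $V$ or $N$.

\begin{lemma}\label{pair}
If $S_1,S_2$ are distant children of a square of level $k<N$, then
\[
\mu_f\{K\text{ meets }V\cap S_1\text{ and }V\cap S_2\}\gtrsim
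\ell_k^{-s}\ga(S_1)\ga(S_2).
\]
\end{lemma}

\begin{proof}
By (P1) it suffices to prove this in the discrete model, for the corresponding
quantities $\|P_{V\cap S}f\|^2$ and $\|P_{V\cap S_1}P_{V\cap S_2}f\|^2$. For $S$ of
side $\ell$ put
\[
j(S)=\ell^s\,\PP(J_4(V\cap S,S)),\qquad j^*(S)=\ell^s\,\PP(J^*(V\cap S,S)),
\]
and let $m(S)$ be the maximum of $j^*$ over $S$ and its descendants down to level
$N$. At level $N$ we have $j\lesssim j^*$: either $V\cap S$ is empty and $j=0$, or
all of $S$ is resampled and RSW gives $\PP(J^*)\gtrsim1$. Lemma \ref{step} with
$\theta=b^{-2-s}/2$ gives
\[
j(S)\le M_\theta\,j^*(S)+\tfrac12\max\{j(S'):S'\text{ is a child of }S\}.
\]
By induction, $j(S)\lesssim m(S)$. Further,
$\ga(S)=\PP\{f(\om)=1,\ f(\om^{V\cap S})=0\}$. This event implies $J_4(V\cap S,S)$
and, independently, four arms from $5S$ to a fixed distance. Hence
$\ga(S)\lesssim j(S)\lesssim m(S)$.

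Let the maximum $m(S_i)$ be attained at $T_i\subset S_i$, and put $V_i=V\cap T_i$,
$J_i^*=J^*(V_i,T_i)$. Take $G$ from Lemma \ref{link}(b) for the two crosses. Given
all sites outside the tabs (the resampled ones included), the events $G,J_1^*,J_2^*$
are increasing in the left and right tabs and decreasing in the others. Their
conditional probabilities depend on disjoint sets of sites. By Harris' inequality,
\[
\PP(G\cap J_1^*\cap J_2^*)\ge\PP(G)\,\PP(J_1^*)\,\PP(J_2^*)\gtrsim
\ell_k^{-s}m(S_1)m(S_2).
\]
On this event the four values of $f$ in \eqref{mixed} are $1,0,0,0$. Finally,
$\|P_{V_1}P_{V_2}f\|$ can only grow when $V_i$ is enlarged to $V\cap S_i$.
\end{proof}

The next argument follows the recursive proof of Lyons' capacity estimate on trees
\cite{Ly}.

\begin{proof}[Proof of Proposition \ref{hit}]
Almost every $K$ avoids all dyadic lines. So it suffices to prove
$\ga(S_0)\lesssim\Cp(\bar V)$. We assume $\ga(S_0)>0$ and discard all squares with
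$\ga=0$.

Let $S$ be of level $k<N$, with children $S_i$. Put $\sigma=\sum\ga(S_i)$ and
$p_i=\ga(S_i)/\sigma$. For any two children, $\sigma-\ga(S)$ is at least the measure
of the event that $K$ meets $V$ in both. We average Lemma \ref{pair} over distant
pairs. Each child is distant from all but at most $n_0$ children, so for a small
constant $c>0$,
\[
\frac1{\ga(S)}-\sum_i\frac{p_i^2}{\ga(S_i)}=\frac1{\ga(S)}-\frac1\sigma
\ge\frac{\sigma-\ga(S)}{\sigma^2}\ge c\,\ell_k^{-s}\Bigl(1-n_0\sum_ip_i^2\Bigr).
\]
By \eqref{one} we may also assume that $1/\ga(S)\ge c\,\ell_N^{-s}$ at level $N$.

Define a probability measure $\nu$ on $\bar V$ by $\nu(S_i)=p_i\nu(S)$, uniform
within the squares of level $N$. Let $e_k=\ell_k^{-s}\sum\nu(S)^2$, the sum being
over level $k$. Multiplying the inequality by $\nu(S)^2$ and summing over $S$, we
get
\[
\frac1{\ga(S_0)}\ge c\,e_N+c\sum_{k<N}(e_k-n_0b^{-s}e_{k+1})
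\ge\frac c2\sum_{k\le N}e_k .
\]
Points at distance at most $\ell_k$ lie in equal or adjacent squares of level $k$,
so $I(\nu)\lesssim\sum_{k\ge0}e_k$. For $k>N$ the $e_k$ decrease geometrically,
since $s<2$. Thus $I(\nu)\lesssim1/\ga(S_0)$.
\end{proof}

\begin{proposition}\label{suff}
Every quasi-clopen set $E$ is admissible.
\end{proposition}

\begin{proof}
Let $S\supset q_0$, and take $F,F'$ as in the definition. An elementary set
separates $F$ from $F'$, so
$x_{F\cup F'}=x_F\vee x_{F'}\le\Phi(E)\vee\Phi(E^c)$. By Proposition \ref{hit},
\[
\|f-Q_{x_{F\cup F'}}f\|^2=\mu_f\{K\not\subset F\cup F'\}
\le\mu_f\{K\not\subset Z\}+\mathrm{const}_Z\cdot\eps .
\]
Let $\eps\to0$, and then let $Z$ exhaust the interior of $q_0$, which contains
$\mu_f$-almost every $K$. We see that $f_{q_0}$ is measurable with respect to
$\Phi(E)\vee\Phi(E^c)$. Such indicators generate $1$.
\end{proof}

\subsection{Every splitting comes from a domain}

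\begin{proposition}\label{split}
If $x$ belongs to a noise-type Boolean algebra containing $B$, then $x=\Phi(E)$ for
some admissible quasi-clopen set $E$.
\end{proposition}

Two lemmas are needed. In $H=H_x\otimes H_{x'}$ we have
$Q_a=Q_{x_a\wedge x}\otimes Q_{x_a\wedge x'}$. So the restrictions of $\Pi$ to $H_x$
and $H_{x'}$ combine into a projection-valued measure on pairs $(K_1,K_2)$, with
$K=K_1\cup K_2$. We keep the notation $\mu_f$ for its scalar measures.

\begin{lemma}\label{disj}
$K_1\cap K_2=\emptyset$ almost everywhere.
\end{lemma}

\begin{proof}
The measure on pairs is a restriction of $\Pi\otimes\Pi$. So it suffices to show
that $\mu_g\times\mu_{g'}$-almost all pairs are disjoint, where $g,g'$ are
polynomials in crossing indicators of rectilinear quads. Both sets avoid the
boundaries of these quads. A compact set away from the boundaries is covered by
$O(r^{-2})$ squares of side $r$. By \eqref{one}, the pairs meeting a common square
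have measure $O(r^{2s-2})$, which tends to $0$.
\end{proof}

For independent $y,y'$ with $y\vee y'=1$ put $M_y=(1-Q_y)(1-Q_{y'})$. The next lemma
uses a two-variable analog of the Friedgut--Kalai--Naor theorem \cite{FKN}.

\begin{lemma}\label{dich}
For any neighborhoods $\mathcal U$ of $0$ and $\mathcal V$ of $1$ in $\La$ there are
rectilinear quads $q_1,\dots,q_m$ and $\eta>0$ such that, if
$\|M_yf_{q_i}\|\le\eta$ for all $i$, then $(y,y')$ lies in
$\mathcal V\times\mathcal U$ or in $\mathcal U\times\mathcal V$.
\end{lemma}

\begin{proof}
Otherwise there are pairs $(y_k,y'_k)$ outside both sets such that $M_{y_k}f_q\to0$
for a dense set of quads, and hence for all quads.

For an indicator $g$ write $g=\E g+u+v+w$, where $u=Q_yg-\E g$, $v=Q_{y'}g-\E g$ and
$w=M_yg$. The function $g_0=g-w$ takes values in $[-1,2]$, so
$\|g_0^2-g^2\|\le3\|w\|$. Since $M_y(g_0^2-g^2)=2uv-w$, we get
\[
\|u\|\,\|v\|=\|uv\|\le2\|w\| .
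\]
Pass to a subsequence along which $Q_{y_k}$ converges weakly. Then
\[
\lim_k\operatorname{Var}(Q_{y_k}f_q)/\operatorname{Var}(f_q)
\]
exists, is continuous in $q$, and by the inequality above takes only the values $0$
and $1$. Any two quads are joined by a path of quads, after a reflection of the
parametrization that leaves $f_q$ unchanged. So the limit does not depend on $q$.
Exchanging $y_k$ and $y'_k$ if needed, we get $Q_{y_k}f_q\to f_q$ for all $q$. The
bounded functions $g$ with $Q_{y_k}g\to g$ form an algebra, which is therefore dense
in $H$. Thus $y_k\to1$, and $y'_k\to0$ by independence, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{split}]
Let $\chi$ be the indicator of four arms across $D(0,1)\setminus D(0,1/\lambda)$,
and $\alpha=\E\chi$. Since $2s>2$, by (P2) we can fix $\lambda$ with
$2\alpha^2\lambda^2<1$. Apply Lemma \ref{dich} to disjoint open neighborhoods
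$\mathcal U,\mathcal V$ such that $\|Q_y\chi\|^2<2\alpha^2$ for $y\in\mathcal U$.

Let $x^{t,r}$ be the image of $x$ under the map $z\mapsto(z-t)/r$ of the plane. By
(P1) it depends continuously on $(t,r)$. Call $(t,r)$ \emph{pure} if
$\|M_xf_{t+rq_i}\|\le\eta$ for all $i$. A pure pair is either \emph{red}
($x^{t,r}\in\mathcal V$, $(x')^{t,r}\in\mathcal U$) or \emph{blue} (the reverse).
Pure pairs form a closed set, on which the color is locally constant.

Let $S$ be an open square, $Z=\bar S$, and let $q_0$ be a larger square. The points
$t\in Z$ such that $(t,r)$ is pure for all $r\le\de$ form a compact set. The color
of such a point does not depend on $r$. So this set is the union of two disjoint
compact sets, $F_\de$ (red) and $F'_\de$ (blue).

\smallskip
\emph{Step 1: the capacity of $U_\de=S\setminus(F_\de\cup F'_\de)$ tends to $0$ as
$\de\to0$.}

Suppose that $\|M_xf_{t+rq_i}\|>\eta$, and let $V$ be the interior of $t+rq_i$. In
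$H=H_V\otimes H_{V'}$, the projection corresponding to the event that both $K_1$ and
$K_2$ meet $V$ is $M_x\otimes1$. Regard $f$ as an $H_V$-valued function of the
configuration outside $V$. By Lemma \ref{copy} with $\eps=\eta^2/4$, with
probability $\gtrsim r^s$ its value is within $\eta/2$ of $f_{t+rq_i}$, and then its
image under $M_x$ has norm at least $\eta/2$. Choosing $d$ such that all $q_i$ lie
in $D(0,d)$, we get
\[
\mu_f(\Gamma_{t,r})\gtrsim r^s,\qquad\text{where }
\Gamma_{t,r}=\{K_1\text{ and }K_2\text{ both meet }D(t,dr)\}.
\]
Let $\nu$ be a probability measure with compact support in $U_\de$. By compactness
there is a Borel function $r(t)\le\de$ with finitely many values such that
$(t,r(t))$ is not pure for any $t$ in the support. Put
\[
Y=\int r(t)^{-s}\,1_{\Gamma_{t,r(t)}}\,\nu(dt).
\]
Then $\int Y\,d\mu_f\gtrsim1$, and $\int Y^2\,d\mu_f\lesssim I(\nu)$ by \eqref{two}.
By the Cauchy--Schwarz inequality, $1/I(\nu)\lesssim\mu_f\{Y>0\}$. Therefore
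\[
\Cp(U_\de)\lesssim\mu_f\{K_1,K_2\ne\emptyset,\
\operatorname{dist}(K_1,K_2)\le2d\de\},
\]
which tends to $0$ by Lemma \ref{disj} and compactness of $K_1,K_2$.

\smallskip
\emph{Step 2: almost everywhere, $K_2$ avoids $F_\de$ and $K_1$ avoids $F'_\de$.}

Let $g$ be a polynomial in crossing indicators of rectilinear quads, and
$r_0\le\de$. Take $t\in F_\de$ at distance at least $r_0$ from the boundaries of
these quads, and put $D=D(t,r_0\lambda^{-k})$. Let $\chi_j$ be the indicator of four
arms across $D(t,r_0\lambda^{-j})\setminus D(t,r_0\lambda^{-j-1})$. Then
$|P_Dg|\le\mathrm{const}\cdot\chi_0\cdots\chi_{k-1}$. The operator $Q_{x'}$ is
positive, commutes with $P_D$, and factorizes over the disjoint annuli. As $t$ is
red,
\[
\|P_DQ_{x'}g\|^2\le\mathrm{const}\prod_{j<k}\|Q_{x'}\chi_j\|^2
\le\mathrm{const}\cdot(2\alpha^2)^k .
\]
The set of all such $t$ is covered by $O(\lambda^{2k})$ of these squares, and
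$(2\alpha^2\lambda^2)^k\to0$. Since $r_0$ is arbitrary and the boundaries are
avoided, $\mu_{Q_{x'}g}\{K\text{ meets }F_\de\}=0$. The vectors $Q_{x'}g$ are dense
in $H_{x'}$. This proves the first claim, and the second is symmetric.

\smallskip
\emph{Step 3.} Let $E$ and $E'$ be the unions of the sets $F_\de$ and $F'_\de$,
respectively, over $\de=1/k$ and over a sequence of squares $S$ exhausting the plane.
They are disjoint $F_\sigma$ sets. Testing with normalized Lebesgue measure gives
$|U|^{s/2}\lesssim\Cp(U)$ for open $U$. So by Step 1, $E\cup E'$ has full measure,
and $E$ is quasi-clopen. By Step 2 and \eqref{inner},
\[
x\le\Phi((E')^c)=\Phi(E),\qquad x'\le\Phi(E^c),
\]
and \eqref{crit} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem 4]
Item (a) follows from Proposition \ref{split}, since $\Phi(\hat A)\subset C$. If $E$
is admissible, that proposition applied to $x=\Phi(E)$, together with injectivity of
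$\Phi$, shows that $E$ is quasi-clopen. The converse is Proposition \ref{suff}.
\end{proof}

\begin{remark}
Let $E$ be a Jordan domain with boundary $\Gamma$. If $\Cp(\Gamma)=0$ then $E$ is
admissible, since small neighborhoods of $\Gamma$ have small capacity. The converse
holds if, for some $c>0$, every small disk centered on $\Gamma$, of radius $r$,
contains disks of radius $cr$ in $E$ and in $E^c$. Indeed, given $F,F'$, for small
$r$ one of these two disks misses $F\cup F'$ up to a null set. Spreading a measure
from $\Gamma$ onto such disks increases its energy by at most a constant factor, so
$\Cp(S\setminus(F\cup F'))\gtrsim\Cp(\Gamma)$ for $S\supset\Gamma$. For example, the
von Koch snowflake is not admissible, because $\log4/\log3>5/4$.
\end{remark}

\end{document}
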